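\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\Roman{section}.\arabic{equation}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\dex}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Ginibre Inequalities for Quantum XY Models of Arbitrary Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

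\begin{document}

\begin{abstract}
We prove the Griffiths--Ginibre inequalities for the quantum XY model with
arbitrary spins, on any finite graph and at any temperature. They were known
for spin $\frac12$, and for spin $1$ in the ground state. We double the system
and rotate one string of the double, which turns two spins $\frac12$ into a
particle hopping on a square. For spin $S$, a trace on the double is then the
difference of the traces for $2S$ and for $2S-2$ bosons on this square, and the
difference is non-negative. As applications we obtain the Gaussian inequality
and a Simon inequality in space and imaginary time. For every spin, a finite
susceptibility implies exponential decay of the two-point function, and the
susceptibility diverges at the boundary of this massive phase. Both statements
hold at positive temperature and in the ground state.
\end{abstract}

\maketitle
\tableofcontents

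\section{Introduction}

We establish the second Griffiths inequality for quantum XY ferromagnets of
every spin. Write $X_x,Y_x,Z_x$ for the spin components at a site $x$, and take
\[
H=-\sum_{x,y}\big(J^1_{xy}X_xX_y+J^2_{xy}Y_xY_y\big)\;,
\qquad J^1_{xy},\,J^2_{xy}\geq0\;.
\]
If $A,A'$ are products of $X$'s and $B$ is a product of $Y$'s, we show that
\begin{equation}\label{Intro}
\ex{AA'}\geq\ex{A}\ex{A'}\;,\qquad |\ex{AB}|\leq\ex{A}\ex{B}\;.
\end{equation}
Moreover $\ex{A}$ increases with each $J^1_{xy}$ and decreases with each
$J^2_{xy}$. The full statement is Theorem~\ref{Thm:Ginibre}. It allows
many-body couplings, fields in the $XY$ plane, spins that vary from site to
site, and operators at different imaginary times.

\subsection{Correlation Inequalities}
Griffiths found his inequalities for the Ising ferromagnet \cite{Gri67}.
Ginibre reduced them to a positivity condition on two copies of a single spin,
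and his formulation includes quantum systems \cite{Gin70}. For classical
rotators, inequalities of the type \eqref{Intro} go back to
\cite{Dun76,KPV76}. The quantum case is delicate: the second inequality fails
for the Heisenberg ferromagnet \cite{HS69}.

For the XY model with spin $\frac12$, the inequalities are due to Gallavotti
\cite{Gal71} and Suzuki \cite{Suz73}. Benassi, Lees, and Ueltschi treated
general couplings for spin $\frac12$ at all temperatures, and for spin $1$ in
the ground state \cite{BLU16}; see also their review \cite{BLU17}. Miyao
studied other quantum models by means of operator cones \cite{Miy16}. To our
knowledge the problem has remained open for spin $1$ at positive temperature,
and for every spin $S\geq\frac32$. We settle all of these cases.

\subsection{The Double and the String Fourier Transform}
One step of our proof resembles an idea of Jaffe and Liu \cite{JL16}. To prove positivity
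for a doubled system, they rotate the diagram of its Hamiltonian by the string
Fourier transform. The rotated coupling is visibly positive, and this
positivity survives in each term of the exponential series. For parafermions,
they read off the coupling in the basis of monomials in the generators.

We work with Ginibre's double in place of the reflection double.
In \S\ref{Sec:SFT} one rotation identifies the double of a spin $\frac12$ with
the algebra of two Majoranas. In the monomial basis, Ginibre's four operators
become the four edges of a square. This recovers the spin-$\frac12$ positivity
of \cite{Gal71,BLU16}.

\subsection{General Spin}
The new step is in \S\ref{Sec:General}. We do not look for a basis of the
doubled spin $S$ in which the four operators have non-negative entries. Only
their traces matter, and traces are additive on exact sequences. The doubled
spin $S$ is the space of $2S$ bosons on the square, modulo a copy of the space
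of $2S-2$ bosons. Bosonic hopping amplitudes grow with the occupation numbers,
so the first trace dominates the second. This gives Ginibre's condition for
every spin, Theorem~\ref{Thm:Trace}.

\subsection{Applications}
In \S\ref{Sec:Ginibre} we deduce long-range order for a class of inhomogeneous
models that need not be reflection positive. In \S\ref{Sec:Ward} we combine
\eqref{Intro} with Ward identities to obtain the Gaussian inequality and a
space-time Simon inequality. In \S\ref{Sec:Massive} we use them to describe the
massive phase of the isotropic model with an easy-plane term $DZ_x^2$. This
includes the insulating ground states at large $D$ for integer spin.

\section{Spin Systems and Their Doubles}\label{Sec:Setting}

\subsection{Hamiltonians}
Let $V_k$ be the irreducible representation of $\mathfrak{sl}_2$ of dimension
$k+1$, so its spin is $S=k/2$. The self-adjoint generators satisfy $[X,Y]=iZ$
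and its cyclic permutations. Fix a finite set $\Lambda$ and spins
$S_x\in\{\frac12,1,\frac32,\ldots\}$, and let
$\mathcal H=\bigotimes_{x\in\Lambda}V_{2S_x}$.

\begin{definition}
An \emph{XY Hamiltonian} is an operator
\begin{equation}\label{Hamiltonian}
H=-P(X)-Q(Y)\;,
\end{equation}
where $P$ and $Q$ are real polynomials in the commuting families
$(X_x)_{x\in\Lambda}$ and $(Y_x)_{x\in\Lambda}$. It is \emph{ferromagnetic} if
all coefficients of $P$ and $Q$ are non-negative. We write $|P|\leq P'$ if each
coefficient of $P'$ is at least the absolute value of the corresponding
coefficient of $P$.
\end{definition}

Since $Z_x^2=S_x(S_x+1)-X_x^2-Y_x^2$, a term $+DZ_x^2$ with $D\geq0$ is
ferromagnetic up to a constant.

\subsection{Schwinger functions}
Fix $0<\beta<\infty$. For operators $O_j$ and times
$\beta\geq s_1\geq\cdots\geq s_n\geq0$, put
\begin{equation}\label{Schwinger}
\ex{O_1(s_1)\cdots O_n(s_n)}
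=\frac{\Tr\big(e^{-(\beta-s_1)H}O_1e^{-(s_1-s_2)H}O_2\cdots O_ne^{-s_nH}\big)}
{\Tr e^{-\beta H}}\;.
\end{equation}
A product listed in another order is first sorted by time. Each factor carries
a label, and we sort equal times by label. The order of the labels is
arbitrary, but it stays fixed within a formula. Thus the symbols $O_j(s_j)$
commute inside the brackets, and we extend the brackets linearly. Taking all
times equal gives the usual Gibbs expectations. By cyclicity of the trace,
\eqref{Schwinger} is invariant under rotations of the time circle
$\mathbb R/\beta\Z$.

\begin{notation}
An \emph{$X$-monomial} is a finite product of symbols $X_x(s)$, with arbitrary
sites and times. A \emph{$Y$-monomial} is defined in the same way. We write
$\ex{M;N}=\ex{MN}-\ex M\ex N$.
\end{notation}

\subsection{The double}
The double of the system is $\mathcal H\otimes\mathcal H$. Write $O$ for
$O\otimes1$ and $\widetilde O$ for $1\otimes O$. For an $X$-monomial $A$ and a
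$Y$-monomial $B$, define
\begin{equation}\label{PlusMinus}
A_\pm=A\pm\widetilde A\;,\qquad B_\pm=\widetilde B\pm B\;.
\end{equation}
The opposite sign conventions for $X$ and $Y$ are essential. We use the same
notation for monomials without time labels, and extend it linearly to $P(X)$
and $Q(Y)$. Let $\mathcal K$ be the set of linear combinations, with
non-negative coefficients, of words in the $X_{x,\pm}$ and $Y_{x,\pm}$, with or
without time labels. It is closed under sums and products.

\begin{proposition}[Ginibre \cite{Gin70}]\label{Prop:Cone}
For every $X$-monomial $A$ and $Y$-monomial $B$, the elements $A_\pm$ and
$B_\pm$ belong to $\mathcal K$.
\end{proposition}

\begin{proof}
If $M,N$ are both $X$-monomials or both $Y$-monomials, then
\[
(MN)_+=\tfrac12(M_+N_++M_-N_-)\;,\qquad
(MN)_-=\tfrac12(M_+N_-+M_-N_+)\;.
\]
Use induction on the degree.
\end{proof}

\section{The Rotation of a Doubled Spin}\label{Sec:SFT}

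In this section and the next we consider one site. The double $V_k\otimes V_k$
is a representation of $\mathfrak g=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, and
$X_\pm,Y_\pm$ are four fixed elements of $\mathfrak g$.

Begin with $W=V_1\otimes V_1$. Choose the real symmetric Majoranas
\[
c_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
c_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and realize spin $\frac12$ by $X=\frac12c_1$, $Y=\frac12c_2$, and
$Z=-\frac i2c_1c_2$. A vector in $W$ is a diagram with two outgoing strings.
Rotating one of them to an incoming string gives the isomorphism
\[
\mathfrak F:W\to M_2(\C)\;,\qquad \mathfrak F(v\otimes w)=vw^{T}\;.
\]
This resembles the one-string rotation of \cite{JL16}. The
target is the algebra generated by $c_1,c_2$, with monomial basis
\[
z_1=1\;,\qquad z_2=c_1\;,\qquad z_3=c_1c_2\;,\qquad z_4=c_2\;.
\]
Let $E_{ij}$ be the matrix unit that maps $z_j$ to $z_i$.

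\begin{proposition}\label{Prop:Square}
After the rotation $\mathfrak F$, one has
\begin{equation}\label{Square}
\begin{aligned}
X_+&=E_{12}+E_{21}\;,&\qquad Y_-&=E_{23}+E_{32}\;,\\
X_-&=E_{34}+E_{43}\;,&\qquad Y_+&=E_{41}+E_{14}\;.
\end{aligned}
\end{equation}
Pictorially,
\[
\xymatrix@C=4pc{
1\ar@{-}[r]^{X_+}\ar@{-}[d]_{Y_+}&c_1\ar@{-}[d]^{Y_-}\\
c_2\ar@{-}[r]_{X_-}&c_1c_2}
\]
\end{proposition}

\begin{proof}
The operator $a\otimes b$ becomes $M\mapsto aMb^T$. As $c_1,c_2$ are symmetric,
\[
X_\pm M=\tfrac12(c_1M\pm Mc_1)\;,\qquad Y_\pm M=\tfrac12(Mc_2\pm c_2M)\;.
\]
Now use $c_1^2=c_2^2=1$ and $c_1c_2=-c_2c_1$. The operator $X_+$ exchanges $1$
with $c_1$, and $X_-$ exchanges $c_2$ with $c_1c_2$. The operator $Y_+$
exchanges $1$ with $c_2$, and $Y_-$ exchanges $c_1$ with $c_1c_2$. Each of them
annihilates the remaining two basis vectors.
\end{proof}

\section{Positivity for General Spin}\label{Sec:General}

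\subsection{Bosons on the square}
Identify $\Sym^kW$ with the homogeneous polynomials of degree $k$ in four
commuting variables $z_1,\ldots,z_4$, and set $\Sym^{-1}W=0$. Write $z^n$ for
the monomial with exponents $n=(n_1,\ldots,n_4)$, and $|n|$ for its degree. The
Lie algebra of endomorphisms of $W$ acts by derivations:
\begin{equation}\label{Hop}
E_{ij}\,z^n=z_i\frac{\partial}{\partial z_j}z^n=n_j\,z^{\,n+e_i-e_j}\;.
\end{equation}
In particular $\mathfrak g$ acts, and $X_\pm,Y_\pm$ are given by
\eqref{Square}.

\begin{lemma}\label{Lem:Bosons}
For every word $w$ in the $E_{ij}$ and every $k\geq1$,
\[
\Tr_{\Sym^kW}(w)\geq\Tr_{\Sym^{k-2}W}(w)\;.
\]
\end{lemma}

\begin{proof}
Let $p(n)$ be the coefficient of $z^n$ in $wz^n$. By \eqref{Hop}, $p(n)\geq0$.
We claim that $p(n+2e_1)\geq p(n)$, and we may assume $p(n)>0$. Then the letters
of $w$ move $n$ along a closed path of exponent vectors, and $p(n)$ is the
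product of one coordinate from each step. The path that starts at $n+2e_1$ is
the translate of this path by $2e_1$. No factor decreases, which proves the
claim.

The map $n\mapsto n+2e_1$ is injective. Therefore
\[
\sum_{|n|=k}p(n)\geq\sum_{|n|=k-2}p(n+2e_1)\geq\sum_{|n|=k-2}p(n)\;.\qedhere
\]
\end{proof}

\subsection{The doubled spin as a quotient}
The following fact is classical. We include the short proof.

\begin{lemma}\label{Lem:Exact}
For $k\geq1$ there is an exact sequence of $\mathfrak g$-modules
\[
0\longrightarrow\Sym^{k-2}W\longrightarrow\Sym^kW
\longrightarrow V_k\otimes V_k\longrightarrow0\;.
\]
\end{lemma}

\begin{proof}
Let $u_1,u_2$ and $v_1,v_2$ be bases of the two factors of $W$, and put
$t_{ab}=u_a\otimes v_b$. Realize $V_k\otimes V_k$ as the polynomials of
bidegree $(k,k)$ in $(u,v)$. The algebra homomorphism $t_{ab}\mapsto u_av_b$
commutes with $\mathfrak g$, and it maps $\Sym^kW$ onto $V_k\otimes V_k$.

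The element $\Delta_0=t_{11}t_{22}-t_{12}t_{21}$ is $\mathfrak g$-invariant and
maps to zero. So multiplication by $\Delta_0$ is an injective module map from
$\Sym^{k-2}W$ into the kernel. It is onto the kernel, because
$\binom{k+3}{3}-\binom{k+1}{3}=(k+1)^2$.
\end{proof}

\begin{theorem}[\bf Ginibre's Condition for Arbitrary Spin]\label{Thm:Trace}
For every $k\geq1$ and every word $w$ in $X_+,X_-,Y_+,Y_-$,
\[
\Tr_{V_k\otimes V_k}(w)\geq0\;.
\]
\end{theorem}

\begin{proof}
The word $w$ is an element of the enveloping algebra of $\mathfrak g$. By
Lemma~\ref{Lem:Exact},
\[
\Tr_{V_k\otimes V_k}(w)=\Tr_{\Sym^kW}(w)-\Tr_{\Sym^{k-2}W}(w)\;.
\]
By Proposition~\ref{Prop:Square}, $w$ acts on both symmetric powers as the same
sum of words in the $E_{ij}$, each with coefficient $1$. Apply
Lemma~\ref{Lem:Bosons} to every term.
\end{proof}

\section{Ginibre Inequalities}\label{Sec:Ginibre}

\subsection{General case}
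We return to the set $\Lambda$ and consider two XY Hamiltonians,
\[
H=-P(X)-Q(Y)\;,\qquad H'=-P'(X)-Q'(Y)\;.
\]
Denote their Schwinger functions by $\ex{\cdot}$ and $\ex{\cdot}'$. Let
$\dex{\cdot}$ be the Schwinger functions of
$\mathbf H=H\otimes1+1\otimes H'$ on the double, where $O(s)$ and
$\widetilde O(s)$ have the same label. The trace factorizes, so
\begin{equation}\label{Factor}
\dex{M\widetilde N}=\ex M\ex N'\;.
\end{equation}

\begin{proposition}\label{Prop:Positive}
Suppose $|P'|\leq P$ and $|Q|\leq Q'$. Then $\dex{M}\geq0$ for every
time-labelled $M\in\mathcal K$.
\end{proposition}

\begin{proof}
With the conventions \eqref{PlusMinus},
\[
-2\mathbf H=(P+P')_++(P-P')_-+(Q+Q')_++(Q'-Q)_-\;.
\]
The four polynomials in parentheses have non-negative coefficients. Hence
$-\mathbf H\in\mathcal K$, by Proposition~\ref{Prop:Cone}.

Expand each exponential in the numerator of \eqref{Schwinger} in its power
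series. This writes the numerator of $\dex M$ as a convergent sum, with
non-negative coefficients, of traces of words in the $X_{x,\pm},Y_{x,\pm}$.
Operators at different sites act on different tensor factors, so each trace is
a product of one-site traces. These are non-negative by
Theorem~\ref{Thm:Trace}.
\end{proof}

\begin{theorem}[\bf Ginibre Inequalities: Arbitrary Spin]\label{Thm:Ginibre}
Let the spins $S_x$ and the inverse temperature $\beta$ be arbitrary. Let
$A,A_1,A_2$ be $X$-monomials, and let $B,B_1,B_2$ be $Y$-monomials.
\begin{itemize}
\item[(i)] If $|P'|\leq P$ and $|Q|\leq Q'$, then
\begin{equation}\label{Comparison}
|\ex A'|\leq\ex A\;,\qquad|\ex B|\leq\ex B'\;.
\end{equation}
\item[(ii)] If $H$ is ferromagnetic, then $\ex A\geq0$, $\ex B\geq0$, and
\begin{equation}\label{Griffiths}
\ex{A_1;A_2}\geq0\;,\qquad\ex{B_1;B_2}\geq0\;,
\end{equation}
\begin{equation}\label{Mixed}
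|\ex{AB}|\leq\ex A\ex B\;.
\end{equation}
\end{itemize}
These inequalities persist in the ground state, defined by the limit
$\beta\to\infty$ with the times fixed.
\end{theorem}

\begin{proof}
Propositions~\ref{Prop:Cone} and \ref{Prop:Positive}, together with
\eqref{Factor}, give
\[
\ex A\pm\ex A'=\dex{A_\pm}\geq0\;,\qquad
\ex B'\pm\ex B=\dex{B_\pm}\geq0\;.
\]
This proves (i). For (ii), take $H'=H$. Then (i) shows that $\ex A$ and $\ex B$
are non-negative. Furthermore
\[
2\ex{A_1;A_2}=\dex{A_{1,-}A_{2,-}}\geq0\;,\qquad
2\ex{B_1;B_2}=\dex{B_{1,-}B_{2,-}}\geq0\;,
\]
and
\[
2\big(\ex A\ex B\pm\ex{AB}\big)=\dex{A_\pm B_\pm}\geq0\;.\qedhere
\]
\end{proof}

\begin{remark}
Unlike its classical counterpart, $\ex{AB}$ can be negative. For one spin
$\frac12$ and $H=0$, the ordering $XYXY$ gives $\ex{AB}=-\frac1{16}$, while
$\ex A\ex B=\frac1{16}$. The ordering $XXYY$ gives $+\frac1{16}$. So
\eqref{Mixed} is attained with both signs.
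\end{remark}

\begin{remark}
The theorem does not extend to a coupling of the third components, of either
sign. Take two spins $\frac12$ and $-\beta H=4aY_1Y_2+4cZ_1Z_2$, with $a>0$.
Then $4\ex{X_1X_2}=-\tanh a\,\tanh c$. This is negative if $c>0$, and it
increases with $a$ if $c<0$.
\end{remark}

\subsection{Comparison of models}
Taking $Q=0$ in \eqref{Comparison} bounds the $X$-correlations of a
ferromagnetic XY model by those of the classical Ising model with the same
spins and the same $P$. For spin $\frac12$ this comparison is discussed in
\cite{BLU17}.

For a bound in the other direction we recall a result of Dyson, Lieb, and Simon
\cite{DLS78} and of Kennedy, Lieb, and Shastry \cite{KLS88}; see also
\cite[\S3]{BU22}. Consider $-J\sum(X_xX_y+Y_xY_y)$ with $J>0$, summed over the
nearest-neighbor bonds of $\Lambda=(\Z/L\Z)^d$, with $L$ even and any spin $S$.
Then
\begin{equation}\label{LRO}
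\liminf_{L\to\infty}\ \frac1{|\Lambda|^2}\sum_{x,y}\ex{X_xX_y}>0
\end{equation}
holds for $d\geq3$ if $\beta J$ is large, and for $d\geq2$ in the ground state.

\begin{corollary}
On the same tori let
$H=-P(X)-\sum_{\{x,y\}}K_{xy}Y_xY_y$, where the sum runs over nearest-neighbor
bonds. Suppose $|K_{xy}|\leq J$. Suppose also that $P$ has non-negative
coefficients, and that each nearest-neighbor term $X_xX_y$ has coefficient at
least $J$. Then \eqref{LRO} holds for $H$ whenever it holds for the isotropic
model.
\end{corollary}

\begin{proof}
Apply \eqref{Comparison} with $H'$ equal to the isotropic Hamiltonian.
\end{proof}

Here the couplings need have no spatial symmetry, and the signs of the $K_{xy}$
are arbitrary.

\section{Ward Identities}\label{Sec:Ward}

In this section we take an isotropic ferromagnet,
\begin{equation}\label{Isotropic}
H=-\sum_{\{u,v\}}J_{uv}(X_uX_v+Y_uY_v)+\sum_uD_uZ_u^2\;,
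\qquad J_{uv},\,D_u\geq0\;,
\end{equation}
where the first sum is over pairs of distinct sites.

\begin{notation}
For a space-time point $p=(x,s)$, write $X_p=X_x(s)$ and $Y_p=Y_x(s)$. Rotation
about the third axis is a symmetry, so we can put
\[
G(p,q)=\ex{X_pX_q}=\ex{Y_pY_q}\geq0\;.
\]
\end{notation}

Let $\Delta\subset\Lambda$ and $Z_\Delta=\sum_{u\in\Delta}Z_u$. Let $I$ be an
open arc $(t_1,t_2)$ of the time circle, or the whole circle, and put
$\Omega=\Delta\times I$. Define a derivation $\delta$ on monomials by
$\delta X_p=-Y_p$ and $\delta Y_p=X_p$ for $p\in\Omega$, and by zero on all
other symbols.

\begin{lemma}\label{Lem:Ward}
Let $O$ be a product of symbols $X_p,Y_p$, none of them at $t_1$ or $t_2$. Then
\begin{equation}\label{Ward}
\begin{split}
\ex{\delta O}={}&\ex{O\,iZ_\Delta(t_2)}-\ex{O\,iZ_\Delta(t_1)}\\
&+\sum_{u\in\Delta,\,v\notin\Delta}J_{uv}
\int_I\ex{O\,(Y_uX_v-X_uY_v)(s)}\,ds\;.
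\end{split}
\end{equation}
If $I$ is the whole circle, the first two terms on the right are absent.
\end{lemma}

\begin{proof}
Rotate the time circle so that $0\leq t_1<t_2\leq\beta$. Let $T$ be the part of
the operator product in \eqref{Schwinger} between $t_1$ and $t_2$. The first
two terms on the right of \eqref{Ward} together replace $T$ by $[iZ_\Delta,T]$.
They cancel for the whole circle, by cyclicity.

Expand this commutator by the Leibniz rule. Since $[iZ,X]=-Y$ and $[iZ,Y]=X$,
the spin factors contribute $\ex{\delta O}$. By Duhamel's formula, the
exponentials contribute the integral over $I$ of an insertion of
\[
[iZ_\Delta,-H]=\sum_{u\in\Delta,\,v\notin\Delta}J_{uv}(X_uY_v-Y_uX_v)\;.
\]
Move this last contribution to the other side.
\end{proof}

\subsection{The Gaussian inequality}
For Ising ferromagnets the next bound is due to Newman \cite{New75}, and for
classical rotators to Bricmont \cite{Bri77}.

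\begin{theorem}[\bf Gaussian Inequality]\label{Thm:Gaussian}
For arbitrary spins and space-time points $p_1,\ldots,p_{2n}$,
\begin{equation}\label{Gaussian}
\ex{X_{p_1}\cdots X_{p_{2n}}}\leq
\sum_{j=2}^{2n}G(p_1,p_j)\,\Big\langle\prod_{i\neq1,j}X_{p_i}\Big\rangle\;.
\end{equation}
In addition, for any points $p,q,a,b$,
\begin{equation}\label{Energy}
\big|\ex{X_pX_q\,;\,X_aX_b+Y_aY_b}\big|\leq G(p,a)G(q,b)+G(p,b)G(q,a)\;.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Omega$ be all of space-time, and take
$O=Y_{p_1}X_{p_2}\cdots X_{p_{2n}}$. Lemma~\ref{Lem:Ward} gives
\begin{equation}\label{Global}
\ex{X_{p_1}\cdots X_{p_{2n}}}
=\sum_{j=2}^{2n}\Big\langle Y_{p_1}Y_{p_j}\prod_{i\neq1,j}X_{p_i}\Big\rangle\;.
\end{equation}
Now \eqref{Gaussian} follows from \eqref{Mixed}.

Let $R$ denote the right side of \eqref{Energy}. By \eqref{Griffiths} and
\eqref{Gaussian},
\[
0\leq\ex{X_pX_q;X_aX_b}\leq R\;.
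\]
Use \eqref{Global} with $(p_1,\ldots,p_4)=(a,b,p,q)$, and bound two of its three
terms by \eqref{Mixed}. This yields
\[
\ex{X_pX_qY_aY_b}\geq\ex{X_pX_qX_aX_b}-R\geq G(p,q)G(a,b)-R\;.
\]
With \eqref{Mixed} once more, $-R\leq\ex{X_pX_q;Y_aY_b}\leq0$. Add the two
estimates.
\end{proof}

\subsection{A Simon inequality in space and time}
Aizenman and Simon showed that local Ward identities give inequalities of
Simon's type for classical rotators \cite{AS80,Sim80}. We follow their method.
The faces of $\Omega$ at constant time produce an additional term, which we
control by writing $iZ$ as a commutator.

\begin{theorem}[\bf Simon Inequality]\label{Thm:Simon}
Let $p\in\Omega$, and let $q$ lie outside the closure of $\Omega$. Write
$u_s=(u,s)$. Then
\begin{equation}\label{Simon}
\begin{split}
G(p,q)\leq{}&2\sum_{u\in\Delta}\ \sum_{t=t_1,t_2}G(p,u_t)\,G(u_t,q)\\
&+\sum_{u\in\Delta,\,v\notin\Delta}J_{uv}\int_I
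\big(G(p,u_s)G(v_s,q)+G(p,v_s)G(u_s,q)\big)\,ds\;.
\end{split}
\end{equation}
The first line on the right is absent if $I$ is the whole circle.
\end{theorem}

\begin{proof}
The function $G$ is continuous in time, so we may assume that the time of $q$
differs from $t_1,t_2$. Take $O=Y_pX_q$ in Lemma~\ref{Lem:Ward}, so that
$\delta O=X_pX_q$. Substitute $iZ_u=X_uY_u-Y_uX_u$. Every term on the right of
\eqref{Ward} then has the form $\pm\ex{Y_pY_a\,X_bX_q}$. Whatever the order of
coinciding times, \eqref{Mixed} bounds it by $G(p,a)G(b,q)$.
\end{proof}

\section{The Massive Phase}\label{Sec:Massive}

Take \eqref{Isotropic} on $\Lambda=(\Z/L\Z)^d$, with $L\geq3$ and the same spin
$S$ at each site. Let $J_{uv}=J$ on nearest-neighbor bonds and $J_{uv}=0$
otherwise, and let $D_u=D$. For $q=(y,s)$ write $G(q)=G((0,0),q)$ and
$\|q\|=\max(|y|_\infty,|s|)$, where distances are taken on the torus and on the
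time circle. The susceptibility is
\[
\chi_{L,\beta}(J,D)=\sum_{y\in\Lambda}\int_0^\beta G(y,s)\,ds>0\;.
\]

\subsection{Estimates in finite volume}
The two arguments below are adapted from Glimm and Jaffe \cite{GJ74} and from
Simon \cite{Sim80}.

\begin{theorem}\label{Thm:Finite}
For all $d,S,L,\beta$ and $J,D\geq0$, the function $\chi=\chi_{L,\beta}$
satisfies
\begin{equation}\label{Lipschitz}
\Big|\frac{\partial\chi^{-1}}{\partial J}\Big|\leq2d\;,\qquad
\Big|\frac{\partial\chi^{-1}}{\partial D}\Big|\leq2\;.
\end{equation}
Moreover,
\begin{equation}\label{Decay}
0\leq G(q)\leq2S^2\,2^{-\|q\|/\ell}\;,\qquad\text{where}\quad
\ell=1+4(1+dJ)\chi\;.
\end{equation}
\end{theorem}

\begin{proof}
By Duhamel's formula,
\[
\partial_JG(p,q)=\sum_{\{u,v\}}\int_0^\beta
\ex{X_pX_q\,;\,(X_uX_v+Y_uY_v)(s)}\,ds\;,
\]
with the sum over bonds. Apply \eqref{Energy}, and sum and integrate over $q$.
Translation invariance in space and time gives
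$|\partial_J\chi|\leq2d\chi^2$. The derivative in $D$ inserts
$\sum_u(X_u^2+Y_u^2)$ instead. So \eqref{Energy} with $a=b$ gives
$|\partial_D\chi|\leq2\chi^2$. This proves \eqref{Lipschitz}.

For real $r>0$, let $\Delta_r=\{u:|u|_\infty\leq r\}$. Let $I_r=(-r,r)$ if
$r<\beta/2$, and let $I_r$ be the whole circle otherwise. Put
\[
\varphi(r)=2\cdot\mathbf 1_{r<\beta/2}\sum_{u\in\Delta_r}\sum_\pm G(u,\pm r)
+J\sum_{\substack{u\in\Delta_r,\ v\notin\Delta_r\\ u\sim v}}
\int_{I_r}\big(G(u,s)+G(v,s)\big)\,ds\;.
\]
A given bond leaves $\Delta_r$ for a set of $r$ of measure at most $1$.
Therefore
\[
\int_0^\infty\varphi(r)\,dr\leq2\chi+2dJ\chi=\tfrac12(\ell-1)\;,
\]
and $\varphi(r)\leq\frac12$ for some $r\in(0,\ell-1]$.

Apply Theorem~\ref{Thm:Simon} with this $\Delta_r\times I_r$ and $p=(0,0)$. All
intermediate points in \eqref{Simon} have norm at most $r+1\leq\ell$. Hence
\[
G(q)\leq\tfrac12\sup_{\|a\|\leq\ell}G(q-a)\qquad\text{for}\quad\|q\|\geq\ell\;.
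\]
H\"older's inequality for traces gives $G\leq S^2$ everywhere. Iterating
$\lfloor\|q\|/\ell\rfloor$ times proves \eqref{Decay}.
\end{proof}

\subsection{The phase boundary}
Define
\[
\chi_\beta=\sup_L\chi_{L,\beta}\quad(\beta<\infty)\;,\qquad
\chi_\infty=\sup_L\,\limsup_{\beta\to\infty}\chi_{L,\beta}\;.
\]
For fixed $\beta\leq\infty$, the \emph{massive phase} is the set of $(J,D)$ in
the quadrant $J,D\geq0$ at which $\chi_\beta$ is finite.

\begin{theorem}[\bf The Massive Phase for Arbitrary Spin]\label{Thm:Massive}
Let $0<\beta\leq\infty$.
\begin{itemize}
\item[(i)] In the massive phase, \eqref{Decay} holds for all $L$ with
$\chi=\chi_\beta$. If $\beta=\infty$ and $\psi$ is a ground state of energy
$E_0$, then the spectral support of $X_0\psi$ lies in
$[E_0+\ell^{-1}\log2,\infty)$.
\item[(ii)] The massive phase is relatively open. If $(J_*,D_*)$ lies outside
it, then
\[
\chi_\beta(J,D)\geq\frac1{2d\,|J-J_*|+2\,|D-D_*|}\;.
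\]
\item[(iii)] The massive phase contains every $(J,D)$ with
$2dJ\,\chi_\beta(0,D)<1$.
\end{itemize}
\end{theorem}

\begin{proof}
The first claim of (i) follows from \eqref{Decay}, letting $\beta\to\infty$ at
fixed $L$ for the ground state. In that limit, $G(0,s)$ is the average of
$\ex{X_0\psi,e^{-s(H-E_0)}X_0\psi}$ over an orthonormal basis of ground states.
Its exponential decay as $s\to\infty$ gives the spectral statement.

The Lipschitz bounds \eqref{Lipschitz} are preserved by infima and lower
limits, so they hold for $1/\chi_\beta$. This proves (ii). Comparing $J$ with
$0$ proves (iii).
\end{proof}

We end with the two standard transitions, taking $J=1$. In both cases
\eqref{LRO} supplies a point outside the massive phase, because long-range
order is incompatible with \eqref{Decay}.

\begin{corollary}
Let $d\geq3$ and $D=0$, and let $S$ be arbitrary. There is a smallest
$\beta_c<\infty$ with $\chi_{\beta_c}=\infty$, and
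\[
\beta_c\geq\frac3{2d\,S(S+1)}\;.
\]
For $\beta<\beta_c$ the two-point function decays exponentially, uniformly in
$L$, and $\chi_\beta\geq\beta/\big(2d(\beta_c-\beta)\big)$.
\end{corollary}

\begin{proof}
Rescaling time gives $\chi_\beta(1,0)=\beta\,\chi_1(\beta,0)$, and
$\chi_1(0,0)=S(S+1)/3$. Apply Theorem~\ref{Thm:Massive} at inverse temperature
$1$.
\end{proof}

\begin{corollary}
Let $d\geq2$, and let $S$ be an integer. There is a largest $D_c\geq0$ with
$\chi_\infty(1,D_c)=\infty$, and
\[
D_c\leq2d\,S(S+1)\;.
\]
For $D>D_c$ the ground state has the exponential decay and the gap of
Theorem~\ref{Thm:Massive}(i), and $\chi_\infty\geq1/\big(2(D-D_c)\big)$.
\end{corollary}

\begin{proof}
At $J=0$ and $D>0$, the ground state of one site has $Z=0$. The operator $X$
connects it to the two states with $Z=\pm1$, which have energy $D$. Each
squared matrix element equals $S(S+1)/4$. Hence $\chi_\infty(0,D)=S(S+1)/D$.
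Apply Theorem~\ref{Thm:Massive}.
\end{proof}

\begin{remark}
The bounds on $\beta_c$ and $D_c$ are the mean-field values. Both critical
points are defined here by the susceptibility. We do not claim that long-range
order begins exactly at these points.
\end{remark}

\end{document}
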